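\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\coker}{coker}
\newcommand{\QQ}{\mathbf{Q}}
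\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Hf}{H^1_{\mathrm{f}}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Non-vanishing twists of given order for elliptic curves of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We study the central $L$-values of an elliptic curve over $\QQ$ twisted by Dirichlet characters of a fixed order $d$, with no assumption on the rank. For $100\%$ of semistable curves, we prove that for every $d \ge 2$ infinitely many of these values are non-zero. For cubic characters this holds for every semistable curve without a rational $3$-isogeny.

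 For an arbitrary curve, we reach the same conclusion whenever $d$ is divisible by a prime $p \ge 11$ of good ordinary reduction, and we treat $p = 3, 5, 7$ under mild conditions. The proof extends the Iwasawa main conjecture to tamely ramified abelian $p$-extensions, and then constructs twists with finite Selmer group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}

Let $E$ be an elliptic curve over $\QQ$, of conductor $N$ and minimal discriminant $\Delta$. For each primitive Dirichlet character $\chi$ we have a twisted $L$-function $L(E, \chi, s)$. By a theorem of Kato \cite{kato}, if $L(E, \chi, 1) \ne 0$ then $\chi$ does not occur in the Mordell--Weil group of $E$ over any abelian field.

\begin{conjecture}[Non-vanishing in fixed order]
 \label{conj:main}
 For every $d \ge 2$, there are infinitely many primitive characters $\chi$ of order $d$ with $L(E, \chi, 1) \ne 0$.
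\end{conjecture}

Much more is expected: for odd prime $d$, the conjectures of David, Fearnley and Kisilevsky \cite{DFK} predict non-vanishing for almost all $\chi$. The case $d = 2$ is classical, but the half-integral weight forms and moment computations which settle it are not available in higher order.

Fearnley, Kisilevsky and Kuwata \cite{FKK} treated odd primes $d$ not dividing the algebraic part of $L(E, 1)$. Kriz and Nordentoft \cite{KN} showed how to produce many non-vanishing twists from a single one. Starting from a quadratic twist, they obtained all even $d$ when $E[2]$ is irreducible; and starting from the trivial character, they obtained most odd $d$ when $L(E, 1) \ne 0$ (see also \cite{FN}).

When $d$ is odd and $L(E, 1) = 0$, the difficulty is to find the first twist. Here \cite{KN} appeals to a conjecture of Kurihara on modular symbols modulo $p$, which for a given non-CM curve is known for a set of primes $p$ of density one. That criterion is not expected to hold when $p$ divides a Tamagawa number; cf.~\cite{buy}.

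\subsection{Our results}

We prove Conjecture \ref{conj:main} in full for almost all semistable curves.

\begin{lettertheorem}
 \label{thm:A}
 Assume that:
 \begin{enumerate}[(i)]
  \item $E$ is semistable.
  \item $E$ has no rational isogeny of prime degree.
  \item For each odd prime $p \mid N$, there is a prime $q \ne p$ with $p \nmid \ord_q \Delta$.
 \end{enumerate}
 Then for every $d \ge 2$ there are infinitely many characters $\chi$ of order $d$ with $L(E, \chi, 1) \ne 0$.
\end{lettertheorem}

When curves are ordered by height, condition (i) holds with positive density, and (ii) holds with density one \cite{duke}. So does (iii), since it is satisfied as soon as two primes divide $\Delta$ exactly once; this is a congruence condition of density about $1/q$ at each prime $q$, and $\sum 1/q$ diverges.

Theorem \ref{thm:A} is proved one prime at a time, and at an ordinary prime semistability plays no role.

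\begin{lettertheorem}
 \label{thm:B}
 Let $p$ be an odd prime such that no curve isogenous to $E$ has a rational point of order $p$. Assume that one of the following holds:
 \begin{enumerate}[(i)]
  \item $p \ge 5$, and $E$ has good ordinary reduction at $p$.
  \item $p = 3$, $E$ has good ordinary reduction at $3$, and either $E[3]$ is reducible or the $3$-adic representation is surjective.
  \item $E$ is semistable, and either $p \nmid N$, or $p \le 7$, or $p \nmid \ord_q \Delta$ for some $q \ne p$.
 \end{enumerate}
 Then Conjecture \ref{conj:main} holds for $E$ and every multiple $d$ of $p$.
\end{lettertheorem}

The condition on torsion is automatic for $p \ge 11$, by Mazur's theorem. Note that $p$ may be anomalous or divide Tamagawa numbers, and that in (i) the module $E[p]$ may be reducible or have small image. Both theorems come from the following implication.

\begin{lettertheorem}
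 \label{thm:C}
 Let $p$ be an odd prime with $p^2 \nmid N$, such that no curve isogenous to $E$ has a rational point of order $p$. Suppose that the Iwasawa main conjecture holds for $E$ over the cyclotomic $\Zp$-extension. Then Conjecture \ref{conj:main} holds for $E$ and every multiple $d$ of $p$.
\end{lettertheorem}

\noindent\emph{Remark}: We do not prove Conjecture \ref{conj:main} for all curves. Our results say nothing about odd $d$ whose prime factors are all additive primes, orders of torsion points in the isogeny class, or primes where the main conjecture is still open. The cases of the main conjecture that we use are listed in Theorem \ref{thm:knownMC}; some are taken from recent preprints.

\subsection{Outline of the paper}

Over an abelian $p$-extension of $\QQ$, Kato's zeta element is a multiple $\lambda$ of a class defined by the minors of a presentation matrix, as in the work of Burns and Sano \cite{BS}. Our first task is to show that $\lambda$ is integral. Since it then lies in a local ring, the main conjecture forces it to be a unit, so the $L$-value of a twist is non-zero whenever its Selmer group is finite. Our second task is to find such a twist.

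Sections \ref{sect:prelim1} and \ref{sect:prelim2} contain preliminaries. In \S\ref{sect:recip} we compute the first-order effect of twisting on Galois cohomology, which is needed for both tasks.

The integrality of $\lambda$ is proved in \S\ref{sect:unit}. When the $p$-adic image contains $\SL_2(\Zp)$, a result of this kind is due to Sakamoto and Kurihara \cite[Theorem 1.3]{SK}. To avoid that hypothesis we use generic Bockstein maps over $\Fp((t))$, as in \cite{xu}, where the technique is attributed to OpenAI and to Fan and Wan. We deform in two directions rather than one, which lets us work over a group ring.

In \S\ref{sect:selmer} we construct the twists. The first two steps follow Mazur and Rubin's method of changing local conditions \cite{MR}. The last step overcomes a parity obstruction, using in effect the tame height pairing of Mazur and Tate \cite{MT}. The main theorems are deduced in \S\ref{sect:main}, and \S\ref{sect:example} gives an example.

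\section{Preliminaries I: the residual representation}
\label{sect:prelim1}

\subsection{Hypotheses}

Until the end of \S\ref{sect:proofC}, $p$ is an odd prime such that
\begin{itemize}
 \item $p^2 \nmid N$;
 \item no curve isogenous to $E$ has a rational point of order $p$.
\end{itemize}
These conditions depend only on the isogeny class. We put $V = V_p E$ and $W = E[p]$, and write $\omega$ for the mod $p$ cyclotomic character. If $W$ is reducible, its constituents $\eta_1, \eta_2$ satisfy $\eta_1 \eta_2 = \omega$, so they are distinct. The first hypothesis shows that they restrict to $1$ and $\omega$, in some order, on inertia at $p$. The second shows that neither is equal to $1$ or $\omega$.

Let $S$ be the set of primes dividing $Np$. For a finite set $\Sigma \supseteq S$, let $G_\Sigma$ be the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma \cup \{\infty\}$. We set
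\[ K_\Sigma = \QQ\big(\mu_p,\ r^{1/p} : r \in \Sigma\big), \]
and let $\cN_\Sigma \subset G_\Sigma$ be the subgroup fixing both $W$ and $K_\Sigma$.

\begin{lemma}\
 \label{lem:image}
 \begin{enumerate}[(a)]
  \item There is an element $\tau \in \Gal(\Qb/\QQ(\mu_{p^\infty}))$ such that $\tau - 1$ is invertible on $W$.
  \item If $Y$ is a subquotient of $W$, then restriction $H^1(G_\Sigma, Y) \to \Hom(\cN_\Sigma, Y)$ is injective.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Suppose that every element fixing $\mu_p$ acts unipotently on $W$. These elements then act through a normal $p$-subgroup, so the constituents of $W$ are powers of $\omega$. Restricting to inertia shows that they are $1$ and $\omega$, which is excluded. So some element fixing $\mu_p$ is not unipotent. Having determinant $1$, it has no eigenvalue $1$, and we take $\tau$ to be its prime-to-$p$ part.

 For (b), let $\bar G$ be the image of Galois in $\GL(W)$. We need $H^1(G_\Sigma / \cN_\Sigma, Y) = 0$, and may assume $Y$ irreducible. The kernel of $G_\Sigma/\cN_\Sigma \to \bar G$ is a sum of copies of $\mu_p$, which is not isomorphic to $Y$. So it suffices to show that $H^1(\bar G, Y) = 0$, and we may assume that $p$ divides $\#\bar G$.

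 If $W$ is irreducible, then $\bar G$ contains $\SL_2(\Fp)$, and the central element $-1$ kills the cohomology. Otherwise let $\eta_1$ be the submodule and $\eta_2$ the quotient. The Sylow $p$-subgroup $U$ is normal, $\bar G$ acts on it by $\eta_1/\eta_2$, and $H^1(\bar G, Y) = \Hom_{\bar G}(U, Y)$. We have $\eta_1/\eta_2 \ne \eta_1$, as $\eta_2 \ne 1$. If $\eta_1/\eta_2 = \eta_2$, then restricting to inertia gives $p = 3$, and so $\eta_1 = \eta_2^2 = 1$, which is excluded.
\end{proof}

\subsection{Auxiliary characters}

Fix a primitive $p$-th root of unity $\zeta$, and use it to identify $\mu_p$ with $\Fp$ as a group. An \emph{auxiliary prime} is a prime $\ell \notin \Sigma$ with $\ell \equiv 1 \bmod p$, together with a place of $\Qb$ above it. We write $g_\ell \in G_\Sigma$ for its Frobenius. By Chebotarev's theorem, the $g_\ell$ are dense in the subgroup fixing $\mu_p$, even after discarding finitely many primes.

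Let $\psi_\ell : G_{\QQ} \to \Fp$ be the character of conductor $\ell$ given on $r \in (\ZZ/\ell\ZZ)^\times$ by $\zeta^{\psi_\ell(r)} \equiv r^{(\ell-1)/p}$, modulo the chosen place. For $r \in \Sigma$ we have $\zeta^{\psi_\ell(r)} = g_\ell(r^{1/p}) / r^{1/p}$. Hence:
\begin{itemize}
 \item if $g_\ell$ fixes $K_\Sigma$, then $\psi_\ell$ vanishes on the decomposition groups at all primes of $\Sigma$;
 \item if $g_\ell$ and $g_{\ell'}$ agree on $K_\Sigma$, then the same is true of $\psi_\ell - \psi_{\ell'}$.
\end{itemize}
Every unramified class $e \in H^1(\QQ_\ell, \mu_p)$ is the Kummer class of a unit. So local class field theory gives
\begin{equation}
 \label{eq:tame}
 \inv_\ell(\psi_\ell \cup e) = \pm e(g_\ell),
\end{equation}
with a sign independent of $\ell$.

\section{Preliminaries II: zeta elements}
\label{sect:prelim2}

\subsection{Complexes and minors}

Let $\Gamma$ be the Galois group of the cyclotomic $\Zp$-extension $\QQ_\infty/\QQ$, and $\Lambda = \Zp[[\Gamma]]$. For a finite set $Q$ of primes $\ell \equiv 1 \bmod p$ outside $S$, let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{\ell \in Q} (\ZZ/\ell\ZZ)^\times$. Then $R_Q = \Lambda[\Delta_Q]$ is a local ring, on which we let Galois act by the inverse of the tautological character. We write $\sigma_a \in R_Q$ for the group element attached to an integer $a$.

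Given a Galois-stable lattice $T \subset V$, put
\[ C_Q = R\Gamma(G_{S \cup Q}, T \otimes R_Q). \]
This is a perfect complex, whose formation commutes with base change \cite{nek}. Since $H^0(\QQ, T/pT) = 0$, the Euler characteristic formula shows that it is represented by a complex
\[ R_Q^{n+1} \xrightarrow{\ A\ } R_Q^n \qquad \text{in degrees $1$ and $2$.} \]

For a matrix $A$ of this shape over any local ring, let $\bm(A) \in \ker A$ be the vector of signed maximal minors. A change of bases, or the addition of an acyclic summand, changes it only by a unit. So we obtain a class $\bm_Q \in H^1(C_Q)$, well defined up to $R_Q^\times$ and compatible with base change.

For $\ell \notin S \cup Q$, let $P_\ell = 1 - a_\ell(E)\ell^{-1}\sigma_\ell^{-1} + \ell^{-1}\sigma_\ell^{-2}$. If $Q \subseteq Q'$, the cone of the inflation map
\begin{equation}
 \label{eq:inflation}
 C_Q \longrightarrow C_{Q'} \otimes^{\mathbf{L}}_{R_{Q'}} R_Q
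\end{equation}
is represented by a square matrix in degrees $1$ and $2$, with determinant $\prod_{\ell \in Q' - Q} P_\ell$.

\subsection{Kato's theorems}

For a character $\chi$ of $\Delta_Q$, let $\Lambda_\chi = \Zp[\chi][[\Gamma]]$, and let $C_{Q, \chi}$ be the base change of $C_Q$ to $\Lambda_\chi$. Suppose $H^1(C_{Q, \chi})$ has rank one, and $\fq$ is a height one prime of $\Lambda_\chi$. We then write $\ind_\fq(z) = j$ to mean that $z$ generates $\fq^j H^1(C_{Q, \chi})_\fq$.

\begin{theorem}[Kato]
 \label{thm:kato}
 For a suitable lattice $T$, there are elements $\bz_Q \in H^1(C_Q) \otimes \Frac R_Q$ with the following properties.
 \begin{enumerate}[(a)]
  \item If $a > 1$ is congruent to $1$ modulo $N$ and prime to $6p$ and to $Q$, then $(a^2 - a\sigma_a)^2 \bz_Q \in H^1(C_Q)$.
  \item If $Q \subseteq Q'$, the image of $\bz_{Q'}$ over $R_Q$ is the inflation of $\big(\prod_{\ell \in Q' - Q} P_\ell\big) \bz_Q$.
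  \item For a finite-order character $\chi$ of $\Gamma \times \Delta_Q$, the specialisation of $\bz_Q$ at $\chi$ lies outside $\Hf(\Qp, V(\chi^{-1}))$ locally at $p$ if and only if $L(E, \chi, 1) \ne 0$.
  \item For a character $\chi$ of $\Delta_Q$, the module $H^2(C_{Q, \chi})$ is torsion, the image $\bz_{Q, \chi}$ of $\bz_Q$ is non-zero, and for every height one prime $\fq \not\ni p$ we have
  \begin{equation}
   \label{eq:katobound}
   \length H^2(C_{Q, \chi})_\fq \le \ind_\fq(\bz_{Q, \chi}).
  \end{equation}
 \end{enumerate}
\end{theorem}

\begin{proof}
 We explain how to read this off from \cite{kato}. Let $f$ be the newform of $E$, and $T = V_{\Zp}(f)(1)$. The lattice $V_{\Zp}(f)$ is generated by the Manin symbols $\delta(f, 1, \xi)$ with $\xi \in \SL_2(\ZZ)$ (Theorem 13.6 of \emph{op.cit.}). Choose $\xi$ so that $\delta(f, 1, \xi)^+$ is a basis of the plus part. Take the integral classes of \S 8 of \emph{op.cit.} for this $\xi$, with $c = d = a$, and divide by $(a^2 - a\sigma_a)^2$. This defines $\bz_Q$, and (a) holds by construction. Note that the factor we divided by is non-zero at every finite-order character.

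 By Theorems 6.6 and 9.7 of \emph{op.cit.}, the dual exponentials of $\bz_Q$ are the twisted $L$-values, with the Euler factors at $S \cup Q$ removed, divided by a fixed period. These Euler factors are non-zero at $s = 1$, which gives (c). Part (b) is Proposition 8.12.

 For (d), we apply Theorems 12.4 and 12.5 of \emph{op.cit.} to the twist of $f$ corresponding to $\chi$. Comparing dual exponentials shows that $\bz_{Q, \chi}$ is a non-zero constant times the zeta element of that form, multiplied by its Euler factors at the primes $r \ne p$ of $S \cup Q$. (In particular $\bz_Q$ is independent of $a$.) Allowing ramification at $r$ multiplies the characteristic ideal of $H^2$ by the same Euler factor, so \eqref{eq:katobound} follows from Theorem 12.5(3). The local term in that theorem vanishes: as $p^2 \nmid N$, the $p$-power torsion of $E$ is finite over the cyclotomic $\Zp$-extension of any finite unramified extension of $\Qp$.
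\end{proof}

We use this lattice $T$ from now on. By (d), there is a unique $\lambda_Q \in \Frac R_Q$ such that
\[ \bz_Q = \lambda_Q \cdot \bm_Q. \]
Putting $A$ in Smith normal form over $(\Lambda_\chi)_\fq$, we find that for every height one prime $\fq$,
\begin{equation}
 \label{eq:ordlambda}
 \ord_\fq \chi(\lambda_Q) = \ind_\fq(\bz_{Q, \chi}) - \length H^2(C_{Q, \chi})_\fq.
\end{equation}

\begin{corollary}
 \label{cor:rational}
 We have $\lambda_Q \in R_Q[1/p]$, and its image under the trivial character of $\Delta_Q$ lies in $\lambda_\varnothing \Lambda^\times$.
\end{corollary}

\begin{proof}
 The ring $R_Q[1/p]$ is a product of the principal ideal domains $\Lambda_\chi[1/p]$, so the first claim follows from \eqref{eq:katobound} and \eqref{eq:ordlambda}. For trivial $\chi$, passing from $\varnothing$ to $Q$ adds $\ord_\fq \prod_{\ell \in Q} P_\ell$ to both terms on the right of \eqref{eq:ordlambda}, by (b) and \eqref{eq:inflation}.
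\end{proof}

\subsection{The main conjecture}

\begin{definition}
 We say \textbf{(MC)} holds if equality holds in \eqref{eq:katobound} for $Q = \varnothing$ and every height one prime of $\Lambda$, including $(p)$. Equivalently, $\lambda_\varnothing \in \Lambda^\times$.
\end{definition}

This is \cite[Conjecture 12.10]{kato}, on the component containing the central point. It does not depend on the lattice. At a good ordinary or multiplicative prime, it is equivalent to the usual formulation with a $p$-adic $L$-function; see \cite[\S 17.13]{kato} and \cite{wuthrich}.

\begin{theorem}
 \label{thm:knownMC}
 Condition (MC) holds in each of the following cases.
 \begin{enumerate}[(a)]
  \item $p$ is good ordinary or multiplicative, $W$ is irreducible, and $W$ is ramified at some multiplicative prime $q \ne p$ \cite{SU}, \cite[Theorem A]{skinner}.
  \item $p$ is good supersingular and $E$ is semistable \cite[Theorem A]{CLW}.
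  \item $p \ge 5$ is good ordinary and $W$ is irreducible \cite[Theorem C]{xu}; see also \cite{rubin} for CM curves and \cite{BCS} for large image.
  \item $p = 3$ is good ordinary and the $3$-adic representation is surjective \cite[Theorem 5.2]{YZ}.
  \item $p$ is good and $W$ is reducible (\cite{CGS} if $p$ is not anomalous, and \cite{KY} in general).\qed
 \end{enumerate}
\end{theorem}

\section{Interlude: twisting to first order}
\label{sect:recip}

\subsection{Setup}

In this section $k$ is either $\Fp$ or a finite extension of $\Fp((t))$. Let $M$ and $M'$ be finite-dimensional continuous $k$-representations of $G_\Sigma$, with a perfect equivariant pairing $\langle\ ,\ \rangle$ into $k(1) = k \otimes \mu_p$. All cochains are continuous, and $\partial$ is the coboundary.

Let $c$ and $c'$ be $1$-cocycles of $G_\Sigma$ in $M$ and $M'$, whose cup product is locally trivial at every $v \in \Sigma$. As $\QQ$ has class number one, $H^2(G_\Sigma, \mu_p)$ injects into the sum of the local groups. So $c \cup c' = \partial b$ for a cochain $b : G_\Sigma \to k(1)$; that is,
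\begin{equation}
 \label{eq:b}
 b(gg') = b(g) + g\,b(g') - \langle c(g), g\,c'(g') \rangle.
\end{equation}
If $g$ fixes $\mu_p$ and $g - 1$ is invertible on $M$, we define
\[ h(g) = b(g) - \big\langle (g-1)^{-1} c(g),\ c'(g) \big\rangle \in k. \]
This is a continuous function of $g$.

\begin{lemma}
 \label{lem:comm}
 Let $\cN \subset G_\Sigma$ be a subgroup acting trivially on $M$, $M'$ and $\mu_p$. Then $b$ is additive on the commutator subgroup $[\cN, \cN]$, and for $u, u' \in \cN$ we have
 \[ b(uu'u^{-1}u'^{-1}) = \langle c(u'), c'(u) \rangle - \langle c(u), c'(u') \rangle. \]
 If $w \in [\cN, \cN]$ and $h(g)$ is defined, then $gw$ and $g$ agree on $K_\Sigma(\mu_{p^\infty})$, and $h(gw) - h(g) = b(w)$.
\end{lemma}

\begin{proof}
 The cocycles $c, c'$ are homomorphisms on $\cN$, so they vanish at $w$. Hence \eqref{eq:b} gives $b(gw) = b(g) + b(w)$ for any $g$ fixing $\mu_p$. This proves the additivity and the formula for $h$. The value on a commutator follows by applying \eqref{eq:b} to both sides of $uu' = (uu'u^{-1}u'^{-1}) \cdot u'u$. Finally, $K_\Sigma(\mu_{p^\infty})$ is abelian over $\QQ(\mu_p)$, so it is fixed by $w$.
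\end{proof}

\subsection{A reciprocity formula}

Let $\ell_1, \ell_1', \dots, \ell_s, \ell_s'$ be distinct auxiliary primes, at whose Frobenius elements $h$ is defined. Suppose that $g_{\ell_i}$ and $g_{\ell_i'}$ agree on $K_\Sigma$. Let $\Sigma'$ be the union of $\Sigma$ and these primes, and put
\[ \psi = \sum_i a_i (\psi_{\ell_i} - \psi_{\ell_i'}), \qquad a_i \in k. \]

\begin{proposition}
 \label{prop:recip}
 Suppose $\psi \cup c = \partial e$ for a cochain $e : G_{\Sigma'} \to M$. Then $e$ is a cocycle locally at each $v \in \Sigma$, and
 \[ \sum_{v \in \Sigma} \inv_v(e \cup c') = \pm \sum_i a_i \big( h(g_{\ell_i}) - h(g_{\ell_i'}) \big). \]
\end{proposition}

\begin{proof}
 The cochain $e \cup c' + \psi \cup b$ is a $2$-cocycle of $G_{\Sigma'}$ in $k(1)$, so its local invariants sum to zero. At $v \in \Sigma$ the character $\psi$ vanishes. So $e$ is a cocycle there, and the invariant is $\inv_v(e \cup c')$.

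 Now let $\ell$ be one of the auxiliary primes. On its decomposition group we have $c = \partial x$, where $x = (g_\ell - 1)^{-1} c(g_\ell)$. Thus $e + \psi \cup x$ is a local cocycle. It is a coboundary, since $H^1(\QQ_\ell, M) = 0$ when $\ell \equiv 1 \bmod p$ and $g_\ell - 1$ is invertible. So the invariant at $\ell$ is that of $\psi \cup (b - x \cup c')$.

 The second factor is an unramified cocycle, whose value at $g_\ell$ is $h(g_\ell)$. The cup product of two unramified classes is zero, so only the term $\psi_\ell$ of $\psi$ contributes. The result follows from \eqref{eq:tame}.
\end{proof}

\section{The main conjecture over tame extensions}
\label{sect:unit}

Fix $Q$, and put $\Sigma = S \cup Q$. In this section we choose $E$ in its isogeny class so that $T \cong T_p E$. Let $B = \Lambda_{(p)}[\Delta_Q]$, a Noetherian local ring with residue field $k = \Frac(\Lambda/p) \cong \Fp((t))$. Our aim is to show that $\lambda_Q \in B$.

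Let $\kappa : G_\Sigma \to \Gamma \subset k^\times$ be the tautological character. We put
\[ M = W \otimes k(\kappa^{-1}), \qquad M' = W \otimes k(\kappa), \]
which are in duality by the Weil pairing. Thus $C_Q \otimes^{\mathbf{L}} k$ computes the cohomology of $M$.

Every non-trivial element of $\Gamma$ is transcendental over $\Fp$. It follows that the factors $P_\ell$ and $a^2 - a\sigma_a$ are units in $B$. In particular \eqref{eq:inflation} becomes a quasi-isomorphism over $B$, so enlarging $Q$ does not change the cohomology of $M$.

Since $\kappa$ has infinite order on every decomposition group at a finite prime, local duality gives $H^2(\QQ_v, M) = 0$ for all $v$. Put
\[ n = \dim_k H^2(G_\Sigma, M), \qquad H = H^1(G_\Sigma, M), \qquad H' = \ker\Big( H^1(G_\Sigma, M') \to \bigoplus_{v \in \Sigma} H^1(\QQ_v, M') \Big). \]
Then $\dim H = n+1$, and $\dim H' = n$ by Poitou--Tate duality.

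\subsection{A generic pencil}

\begin{proposition}
 \label{prop:pencil}
 Suppose $W$ is irreducible. For every $j \ge 1$, there are distinct auxiliary primes $\ell_1, \ell_1', \ell_2, \ell_2'$, all congruent to $1$ modulo $p^j$, with the following property. Let $\beta_i : H \to H^2(G_\Sigma, M)$ be cup product with $\psi_{\ell_i} - \psi_{\ell_i'}$. Then $x\beta_1 + y\beta_2$ is surjective for every non-zero $(x, y) \in \bar{k}^2$.
\end{proposition}

\begin{proof}
 Choose cocycles representing bases of $H$ and $H'$, choose a cochain $b$ for each pair of them, and extend bilinearly. Then $b(g)$ and $h(g)$ become bilinear forms on $H \times H'$. Let $\cN \subset G_\Sigma$ be the subgroup fixing $W$ and $\QQ_\infty$. We claim that $b([\cN, \cN])$ is Zariski-dense in the space of all bilinear forms.

 Let $X$ be the image of the evaluation map
 \[ \cN \longrightarrow \Hom_k(H, M) \oplus \Hom_k(H', M'). \]
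 It is a Galois-stable subgroup. Choose $g_0$ acting trivially on $W$, with $\gamma = \kappa(g_0) \ne 1$. This element is central in $G_\Sigma/\cN$, and acts on $M$ and $M'$ by the scalars $\gamma^{-1}$ and $\gamma$. Hence $G_\Sigma/\cN$ has no cohomology with these coefficients, and no non-zero class in $H$ or $H'$ vanishes on $\cN$. The representations $M$ and $M'$ are non-isomorphic, and they are absolutely irreducible since $W$ is irreducible and odd. So $X$ spans the target over $k$.

 By Lemma \ref{lem:comm}, it follows that the span of $b([\cN, \cN])$ contains every form of rank one, and so is the whole space. Moreover, $g_0 + g_0^{-1}$ acts on $X$ as the scalar $\gamma + \gamma^{-1}$. So $X$, and therefore $b([\cN, \cN])$, is a module over the infinite ring $\Fp[\gamma + \gamma^{-1}]$. This proves the claim.

 Consider the pairs of forms for which every non-trivial $\bar k$-linear combination has rank $n$. They make up a Zariski-open set, because $\mathbf{P}^1$ is proper. It is non-empty, as it contains the pair of matrices $(I_n\ 0)$, $(0\ I_n)$. By the claim, it contains $(b(w_1), b(w_2))$ for some $w_i \in [\cN, \cN]$.

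 Let $\tau$ be as in Lemma \ref{lem:image}. Choose the four primes so that $g_{\ell_i}$ is close to $\tau w_i$ and $g_{\ell_i'}$ is close to $\tau$. If the approximation is good enough, then by Lemma \ref{lem:comm} the primes are $1$ modulo $p^j$, the elements $g_{\ell_i}$ and $g_{\ell_i'}$ agree on $K_\Sigma$, and the pair of forms $h_i = h(g_{\ell_i}) - h(g_{\ell_i'})$ lies in our open set.

 Now let $(x, y) \ne 0$ be defined over a finite extension of $k$, and extend scalars to it. If $c$ lies in the kernel of $x\beta_1 + y\beta_2$, then Proposition \ref{prop:recip} gives $(xh_1 + yh_2)(c, c') = 0$ for every $c' \in H'$, because $c'$ is locally trivial on $\Sigma$. So the kernel has dimension at most one, and the map is surjective.
\end{proof}

\subsection{A lemma on leading terms}

\begin{lemma}
 \label{lem:leading}
 Let $B_0$ be an Artinian local ring of length $e$ with residue field $k$. Put $R = B_0[[x, y]]$ and $I = (x, y)$. Let $A$ be an $n \times (n+1)$ matrix over $R$, whose image over $k[[x, y]]$ is congruent to $x\beta_1 + y\beta_2$ modulo $I^2$. Suppose this pencil has rank $n$ at every non-zero point of $\bar k^2$. Then
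 \[ A\xi \in I^{e+1} R^n \quad\Longrightarrow\quad \xi \in R \cdot \bm(A) + I R^{n+1}. \]
\end{lemma}

\begin{proof}
 The maximal minors of the pencil have no common factor, so they generate its kernel over $k[x, y]$. They also give the initial form of $\bm(\bar A)$, where $\bar A$ is the image of $A$ over $k[[x, y]]$.

 Suppose that $\bar A \xi \equiv 0 \bmod I^m$ for some $\xi \in k[[x, y]]^{n+1}$. If the initial form of $\xi$ has degree less than $m-1$, it is killed by the pencil, so we can remove it by subtracting a multiple of $\bm(\bar A)$. Repeating this, we see that $\xi$ is a multiple of $\bm(\bar A)$ modulo $I^{m-1}$.

 Now take a composition series $B_0 = J_0 \supset \dots \supset J_e = 0$, and let $\xi$ be as in the statement. We show by induction on $i$ that
 \[ \xi \in R \cdot \bm(A) + I^{e+1-i} R^{n+1} + J_i R^{n+1}. \]
 This is clear for $i = 0$. Given such a decomposition, its last term $\xi'$ satisfies $A\xi' \equiv 0 \bmod I^{e+1-i}$. Applying the previous paragraph to the image of $\xi'$ in $(J_i R / J_{i+1} R)^{n+1} \cong k[[x, y]]^{n+1}$ gives the decomposition for $i+1$. The case $i = e$ is the lemma.
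\end{proof}

\subsection{Integrality}

\begin{theorem}
 \label{thm:unit}
 We have $\lambda_Q \in R_Q$. If (MC) holds, then $\lambda_Q \in R_Q^\times$.
\end{theorem}

\begin{proof}
 Since $R_Q$ is free over $\Lambda$, we have $R_Q = R_Q[1/p] \cap B$. As $R_Q$ is local, both assertions will follow from Corollary \ref{cor:rational} once we know that $\lambda_Q \in B$. Fix a minimal model $B^{n+1} \to B^n$ of $C_Q \otimes B$. By Theorem \ref{thm:kato}(a), $\bz_Q$ is a vector in $B^{n+1}$, and we must show that it lies in $B\bm_Q$.

 If $n = 0$ there is nothing to prove. This is the case when $W$ is reducible, by the Ferrero--Washington theorem \cite{FW} for the abelian field cut out by $\eta_1$ and $\eta_2$. So we assume that $W$ is irreducible.

 Let $m \ge 1$, put $B_0 = B/p^m$, and let $e$, $R$, $I$ be as in Lemma \ref{lem:leading}. Choose $j$ so large that $1+x$ and $1+y$ have order dividing $p^j$ in $R/I^{e+1}$. Let $Q'$ be the union of $Q$ and the four primes of Proposition \ref{prop:pencil}. Lift $\psi_{\ell_i} - \psi_{\ell_i'}$ to a character $\tilde\psi_i : \Delta_{Q' - Q} \to \ZZ/p^j$. We extend the natural map $R_Q \to B_0$ to a homomorphism
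 \[ R_{Q'} \longrightarrow R/I^{e+1}, \qquad g \longmapsto (1+x)^{\tilde\psi_1(g)} (1+y)^{\tilde\psi_2(g)} \quad \text{for } g \in \Delta_{Q' - Q}. \]

 Take a minimal model for the base change of $C_{Q'}$ along this map, and lift its matrix to a matrix $A$ over $R$. Over $k[x, y]/I^2$, the differential of a minimal complex is the connecting homomorphism of the first-order deformation of $M$. This is cup product with the deforming character. So, up to sign, $A$ satisfies the hypothesis of Lemma \ref{lem:leading}.

 By Theorem \ref{thm:kato}(a), $\bz_{Q'}$ gives a vector killed by $A$ modulo $I^{e+1}$. The lemma shows that it becomes a multiple of $\bm(A)$ when we set $x = y = 0$. But at $x = y = 0$ the complex is quasi-isomorphic to $C_Q \otimes^{\mathbf{L}} B_0$, and $\bz_{Q'}$ becomes a unit times $\bz_Q$, by Theorem \ref{thm:kato}(b). Hence
 \[ \bz_Q \in B\bm_Q + p^m B^{n+1}. \]
 This holds for all $m$, so $\bz_Q \in B\bm_Q$ by Krull's intersection theorem.
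\end{proof}

\begin{corollary}
 \label{cor:converse}
 Assume (MC). Let $\chi$ be a character of $p$-power order, unramified at $S$. Then
 \[ \Hf(\QQ, V(\chi)) = 0 \quad\Longrightarrow\quad L(E, \chi, 1) \ne 0. \]
\end{corollary}

\begin{proof}
 Let $Q$ be the set of primes where $\chi$ ramifies. As $\chi^{-1}$ is conjugate to $\chi$ over $\Qp$, the Selmer group of $V(\chi^{-1})$ also vanishes. Since $E$ has finite torsion over each non-archimedean local field, the local $H^0$ and $H^2$ of $V(\chi^{\pm 1})$ vanish at all finite primes, and so does the local $H^1$ away from $p$. Poitou--Tate duality therefore gives $H^2(G_\Sigma, V(\chi^{-1})) = 0$.

 So $\bm_Q$ has non-zero specialisation at $\chi$, and by Theorem \ref{thm:unit} the same is true of $\bz_Q$. This class is not in the Selmer group, so it fails the local condition at $p$. We conclude by Theorem \ref{thm:kato}(c).
\end{proof}

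\section{Twists with finite Selmer group}
\label{sect:selmer}

\subsection{Local conditions}

Let $\cO = \Zp[\zeta]$ and $\varpi = \zeta - 1$, so that $\varpi^2$ divides $p$. Let $\psi : G_{\QQ} \to \Fp$ be a character which is locally trivial at every prime of $S$. We put
\[ \chi = \zeta^\psi, \qquad A_\psi = E[p^\infty] \otimes_{\Zp} \cO(\chi). \]
Let $\Sel(A_\psi)$ be the Bloch--Kato Selmer group. Its local condition is $E(\Qp) \otimes \Qp/\Zp \otimes \cO$ at $p$, and zero elsewhere. It is finite if and only if $\Hf(\QQ, V(\chi)) = 0$.

We have $A_\psi[\varpi] = W$ and $H^0(\QQ, A_\psi) = 0$. So $H(\psi) = \Sel(A_\psi)[\varpi]$ is the subgroup of $H^1(\QQ, W)$ cut out by the preimages $\cF_v$ of the local conditions. These are as follows.
\begin{itemize}
 \item If $v \in S$, then $\cF_v$ is the Kummer image of $E(\QQ_v)/p$, since $A_\psi$ is locally a sum of copies of $E[p^\infty]$.
 \item If $v \notin S$ and $\psi$ is unramified at $v$, then $\cF_v$ is the unramified subgroup.
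 \item If $\psi$ ramifies at a prime $\ell$ which splits completely in $\QQ(W)$, then $H^0(\QQ_\ell, A_\psi) = W$. Here $\cF_\ell$ is the image of the connecting map, namely $W \otimes \psi \subset W \otimes H^1(\QQ_\ell, \Fp)$.
\end{itemize}
Each of these is its own orthogonal complement under the Weil pairing. We call $\psi$ \emph{admissible} if it is locally trivial on $S$ and ramifies only at primes split completely in $\QQ(W)$. The zero character is admissible.

Given an admissible $\psi$, let $\Sigma$ consist of $S$ and the primes where $\psi$ ramifies. If $g_\ell \in \cN_\Sigma$, then $\psi + \psi_\ell$ is again admissible. Its local conditions differ from those of $\psi$ only at $\ell$, where the new condition meets the unramified one trivially. We shall use the following observation for subquotients $Y$ of $W$.

\begin{lemma}
 \label{lem:drop}
 Take a Selmer structure on $Y$ which is unramified at $\ell$, and whose dual Selmer group surjects onto $H^1_{\mathrm{ur}}(\QQ_\ell, Y^*(1))$. Replace the condition at $\ell$ by one meeting $H^1_{\mathrm{ur}}(\QQ_\ell, Y)$ trivially. Then the new Selmer group is the kernel of localisation at $\ell$ on the old one.
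\end{lemma}

\begin{proof}
 By global reciprocity, a class satisfying the conditions away from $\ell$ is orthogonal at $\ell$ to the dual Selmer group. So it is unramified at $\ell$.
\end{proof}

\subsection{Choice of curve}

Let $W_1 \subset W$ be a Galois-stable line, with quotient $W_2 \cong W_1^*(1)$. There are at most two such lines. Let $H_1(\psi)$ and $H_2(\psi)$ be the Selmer groups of $W_1$ and $W_2$, for the preimages and the images of the $\cF_v$ respectively. These two structures are dual, and there is an exact sequence
\[ 0 \to H_1(\psi) \to H(\psi) \to H_2(\psi). \]
Let $\varphi$ be the isogeny with kernel $W_1$, and $\varphi_v$ the map it induces on $\QQ_v$-points. For admissible $\psi$, the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
\[ \dim H_1(\psi) - \dim H_2(\psi) = \delta(\varphi), \qquad \text{where } \delta(\varphi) = \sum_{v \in S \cup \{\infty\}} \big( \dim \coker \varphi_v - \dim \ker \varphi_v \big). \]
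The primes where $\psi$ ramifies contribute nothing, since there both the local condition and $H^0(\QQ_\ell, W_1)$ are lines.

The quantity $\delta$ is additive under composition. It is zero for multiplication by $p$, where the terms at $p$ and $\infty$ cancel. So the dual isogeny has $\delta(\hat\varphi) = -\delta(\varphi)$. If $\delta(\varphi) > 0$, replace $E$ by $E/W_1$, and repeat. We never retrace a step, so the composite is a cyclic isogeny; as $V$ is irreducible, the process stops. We may therefore assume that
\begin{equation}
 \label{eq:sink}
 \dim H_1(\psi) \le \dim H_2(\psi) \quad \text{for every stable line and every admissible $\psi$.}
\end{equation}

\subsection{Construction of the twist}

\begin{theorem}
 \label{thm:selmer}
 Let $D \ge 1$. There is a character $\chi$ with $\chi^p = 1$, of conductor prime to $DNp$, such that $\Hf(\QQ, V(\chi)) = 0$.
\end{theorem}

\begin{proof}
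 We start from $\psi = 0$, and take all auxiliary primes coprime to $D$. If at any stage $\Sel(A_\psi)$ is finite we stop, so we may always assume that $H(\psi) \ne 0$.
 \smallskip

 \emph{Step 1: we arrange that $H_1(\psi) = 0$ for every stable line.} By \eqref{eq:sink} and the exact sequence, $H_2(\psi) \ne 0$ for every stable line. Pick a non-zero class in each of the groups $H_1(\psi)$, $H_2(\psi)$ which is non-zero. By Lemma \ref{lem:image}(b), these give non-zero equivariant homomorphisms on $\cN_\Sigma$. At most two take values in $\eta_1$, and at most two in $\eta_2$.

 Their joint image is the sum of its $\eta_1$-part and its $\eta_2$-part, and a vector space is never the union of two proper subspaces. So there is a $u \in \cN_\Sigma$ at which none of them vanishes. Choose $g_\ell$ close to $u$, and replace $\psi$ by $\psi + \psi_\ell$. By Lemma \ref{lem:drop}, each non-zero $H_1$ loses a dimension, and each zero $H_1$ stays zero. We repeat until all of them vanish.

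 It now follows that
 \begin{equation}
  \label{eq:span}
  c(\cN_\Sigma) = W \quad \text{for every non-zero } c \in H(\psi).
 \end{equation}
 Indeed, $c(\cN_\Sigma)$ is Galois-stable, and non-zero by Lemma \ref{lem:image}(b). If it were a line $W_1$, the same lemma would show that $c$ maps to zero in $H^1(\QQ, W_2)$, so that $c \in H_1(\psi)$.
 \smallskip

 \emph{Step 2: we arrange that $\dim H(\psi) = 1$.} Suppose that $\dim H(\psi) \ge 2$. The evaluation maps $H(\psi) \to W$ at elements of $\cN_\Sigma$ form a vector space. If all had rank at most one, they would either have images in a common line, or vanish on a common hyperplane. Both possibilities contradict \eqref{eq:span}.

 So we can choose $g_\ell \in \cN_\Sigma$ such that $H(\psi)$ surjects onto $H^1_{\mathrm{ur}}(\QQ_\ell, W) = W$. By Lemma \ref{lem:drop}, $H(\psi + \psi_\ell)$ is a subspace of $H(\psi)$ of codimension two. In particular the groups $H_1$ remain zero, so \eqref{eq:span} still holds, and we can repeat.
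 \smallskip

 \emph{Step 3: the last class.} Let $c$ be a cocycle generating $H(\psi)$. As the $\cF_v$ are isotropic, \S\ref{sect:recip} applies with $M = M' = W$ and $c' = c$. By \eqref{eq:span}, there are $u, u' \in \cN_\Sigma$ with $\langle c(u), c(u') \rangle \ne 0$. Let $w$ be their commutator, and choose $g_\ell$ close to $\tau w$ and $g_{\ell'}$ close to $\tau$. Lemma \ref{lem:comm} gives
 \begin{equation}
  \label{eq:height}
  h(g_\ell) - h(g_{\ell'}) = -2\langle c(u), c(u') \rangle \ne 0.
 \end{equation}
 The character $\psi' = \psi_\ell - \psi_{\ell'}$ is locally trivial on $\Sigma$, and the local $H^1$ of $W$ vanishes at $\ell$ and $\ell'$. So $H(\psi + \psi') = H(\psi)$.

 Suppose that $\Sel(A_\psi)$ and $\Sel(A_{\psi + \psi'})$ are both infinite. Then $c$ is divisible by $\varpi$ in each of them. We may identify $A_\psi[\varpi^2]$ with $W \otimes \Fp[\varpi]/(\varpi^2)$, twisted by $1 + \varpi\psi$, and likewise for $\psi + \psi'$. So the two lifts of $c$ are represented by cocycles $c + \varpi e_0$ and $c + \varpi e_1$, where
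 \[ \partial e_0 = -\psi \cup c, \qquad \partial e_1 = -(\psi + \psi') \cup c. \]
 Thus $e = e_0 - e_1$ satisfies $\partial e = \psi' \cup c$.

 At $v \in \Sigma$ the two Galois modules coincide, and $\varpi e$ is the difference of two classes satisfying the local condition. So the class of $e$ lies in $\cF_v$, and $\inv_v(e \cup c) = 0$. Proposition \ref{prop:recip} now contradicts \eqref{eq:height}. Hence one of the two Selmer groups is finite.
\end{proof}

\section{Non-vanishing of twists}
\label{sect:main}

\subsection{Adjusting the order}

The following is a qualitative form of the propagation principle of \cite{KN}. We include the short proof.

\begin{lemma}
 \label{lem:propagate}
 Let $\chi$ be an even character of conductor $m$ prime to $N$, with $L(E, \chi, 1) \ne 0$. Let $r^j > 1$ be a prime power, and $\nu$ a valuation of $\Qb$ above $r$. Let $\mathcal{P}$ be an infinite set of primes $\ell \nmid mN$ such that
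 \[ \ell \equiv 1 \bmod 2r^j, \qquad \nu\big(a_\ell(E) - \chi(\ell) - \bar\chi(\ell)\big) = 0. \]
 Then there are infinitely many even characters $\eta$ of order $r^j$, ramified only in $\mathcal{P}$, with $L(E, \chi\eta, 1) \ne 0$.
\end{lemma}

\begin{proof}
 Let $[x]$ be the plus modular symbol of $E$; its values are rational, with bounded denominators. Choose distinct $\ell_1, \dots, \ell_s \in \mathcal{P}$, and characters $\eta_i$ of order $r^j$ and conductor $\ell_i$. These are even. Put $m' = m\ell_1 \cdots \ell_s$. For $J \subseteq \{1, \dots, s\}$, let $\eta_J = \prod_{i \in J} \eta_i$ and
 \[ \theta_J = \sum_{a \in (\ZZ/m'\ZZ)^\times} \overline{\chi\eta_J}(a)\, [a/m']. \]
 By the norm relations and the interpolation formula \cite[\S 1]{MT}, $\theta_J$ is a multiple of $L(E, \chi\eta_J, 1)$. Moreover, $\theta_\varnothing$ is $\prod_i (a_{\ell_i}(E) - \chi(\ell_i) - \bar\chi(\ell_i))$ times a non-zero number depending only on $\chi$. So $\nu(\theta_\varnothing)$ is finite and independent of our choices. On the other hand,
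 \[ \sum_J (-1)^{\#J} \theta_J = \sum_a \bar\chi(a)\, [a/m'] \prod_{i=1}^s \big(1 - \bar\eta_i(a)\big), \]
 whose valuation tends to infinity with $s$. So for large $s$ there is a non-empty $J$ with $\theta_J \ne 0$, and $\eta_J$ has order $r^j$. Repeating with disjoint sets of primes gives infinitely many such characters.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
\label{sect:proofC}

By Theorem \ref{thm:selmer} and Corollary \ref{cor:converse}, there is a character $\chi$ of conductor prime to $2dN$, with $\chi^p = 1$ and $L(E, \chi, 1) \ne 0$. We apply Lemma \ref{lem:propagate} once for each prime power $r^j$ exactly dividing $d$, always using primes not dividing $2dN$, and replacing $\chi$ by $\chi\eta$ each time.

We begin with $r = p$. If the Frobenius of $\ell$ is close to $\tau$, then $\ell \equiv 1 \bmod 2p^j$ and $a_\ell(E) \not\equiv 2 \bmod p$. Since $\chi(\ell)$ is congruent to $1$, such primes satisfy the hypothesis of the lemma. After this step $\chi$ has order $p^j$.

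Now let $r \ne p$. The field cut out by $\chi$ is linearly disjoint from $\QQ(E[2r^j])$, since no prime ramifies in both. So there are infinitely many $\ell$ which split completely in $\QQ(E[2r^j])$ and have $\chi(\ell) = \zeta$. For these, $a_\ell(E) - \chi(\ell) - \bar\chi(\ell)$ is congruent to $2 - \zeta - \zeta^{-1}$, which is a unit above $r$. So the lemma applies again. The final application gives infinitely many characters of order $d$.\qed

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

For Theorem \ref{thm:B}, it remains to check (MC). In cases (i) and (ii) this is Theorem \ref{thm:knownMC}(c)--(e).

In case (iii), $W$ is irreducible: otherwise, by semistability, its constituents would be unramified outside $p$, and so equal to $1$ and $\omega$. If $p$ is supersingular we use Theorem \ref{thm:knownMC}(b). Otherwise we use part (a), for which we need a prime $q \ne p$ with $p \nmid \ord_q \Delta$. If there were none, Ribet's theorem \cite{ribet} would show that $W$ arises from a cusp form of weight $2$, of level $1$ if $p \nmid N$ and of level $p$ if $p \mid N$. There are no such forms of level $1$, $3$, $5$ or $7$. In the remaining case the existence of $q$ is part of the hypothesis.

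For Theorem \ref{thm:A}, if $d$ has an odd prime factor $p$ we apply Theorem \ref{thm:B}(iii). If $d$ is a power of $2$, then since $E[2]$ is irreducible the assertion is contained in \cite[Theorem 1.1]{KN}.\qed

\section{A numerical example}
\label{sect:example}

Consider the curve
\[ E : y^2 + xy = x^3 - x^2 - 4x + 4. \]
It has $\Delta = 2^2 \cdot 223$ and $c_4 = 201$, so it is semistable of conductor $446$. Condition (iii) of Theorem \ref{thm:A} holds for $p = 223$, with $q = 2$.

Counting points gives $\#E(\mathbf{F}_3) = 7$ and $\#E(\mathbf{F}_5) = 10$. A rational $p$-isogeny of a semistable curve forces a point of order $p$ in its isogeny class, and then $p$ would divide both of these numbers. So $E$ has no isogeny of prime degree and no torsion. In particular the point $(2, 0)$ has infinite order, and $L(E, 1) = 0$.

The prime $3$ is supersingular, with $a_3(E) = -3$, and the prime $5$ is anomalous. Neither causes any difficulty: Theorem \ref{thm:A} shows that $E$ has infinitely many non-vanishing twists of every order $d \ge 2$.

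\end{document}
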